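# Approximating Edit Distance Between Run-Length Encoded Strings in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Edit distance and Dynamic Time Warping (DTW) are the two standard ways of comparing strings by aligning them. If the strings are run-length encoded, with $k$ and $\ell$ runs, then both distances can be computed exactly in $\tilde O(k\ell)$ time, and this is conditionally optimal.

Can approximation beat the $k\ell$ bound? For DTW, recent work gives a conditional negative answer. For edit distance, the known fast approximation algorithms need the strings to be decompressed first.

We show that, for edit distance, approximation removes the quadratic dependence altogether. For every fixed $\epsilon>0$, our randomized algorithm computes a $(1+\epsilon)$-approximation in $(k+\ell)^{1+o(1)}$ time, up to a factor polylogarithmic in the uncompressed length and the largest cost. The edit costs may come from any metric on an alphabet of any size. The algorithm also handles non-metric substitution costs on small alphabets, and it gives a constant-factor approximation for DTW with a warping penalty.

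## 1 Introduction

The *edit distance* $\mathrm{ED}(x,y)$ is the least cost of turning a string $x$ into a string $y$ by inserting, deleting, and substituting letters. The costs are given by a function $\delta$ on the alphabet $\Sigma$ together with a gap symbol $\bot$. Substituting $b$ for $a$ costs $\delta(a,b)$, and inserting or deleting $a$ costs $\delta(a,\bot)$. *Dynamic Time Warping* (DTW) is the analogous measure for time series, in which letters are duplicated rather than inserted or deleted.

Dynamic programming computes both distances in $O(N^2)$ time on strings of total length $N$. Under the Strong Exponential Time Hypothesis, neither has a strongly subquadratic algorithm [BI15, ABW15, BK15].

Many inputs consist of long runs of equal letters, and are stored in *run-length encoded* (RLE) form, as lists of letters with multiplicities. The input size is then the number of runs, say $k$ for $x$ and $\ell$ for $y$, and $N$ may be exponentially larger. A line of work going back to Bunke and Csirik [BC95] led to an $O(k\ell\log(k\ell))$-time algorithm for unit-cost edit distance [CGKMU19]. For DTW, Xi and Kuszmaul [XK22] gave a $(1+\epsilon)$-approximation in $\tilde O(k\ell/\epsilon^3)$ time. They asked whether an exact near-quadratic algorithm exists, and whether approximation can be made asymptotically faster.

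Both questions have since been answered. DTW can be computed exactly in $\tilde O(k\ell)$ time [BGMW24]. Under the Orthogonal Vectors Hypothesis, it has no constant-factor approximation in $\tilde O((k\ell)^{1-\Omega(1)})$ time [Wan26]. So the two distances have the same exact complexity on RLE strings, and for DTW approximation does not help. To our knowledge, no constant-factor approximation in $\tilde O((k\ell)^{1-\Omega(1)})$ time was known for edit distance either.

**This paper: An Almost-Linear Approximation Scheme.** Let $n=k+\ell$, and let $\delta$ be any metric on $\Sigma\cup\{\bot\}$ with integer values at most $\Delta$. For every fixed $\epsilon>0$, we compute a $(1+\epsilon)$-approximation of $\mathrm{ED}(x,y)$, with high probability, in time
$$n^{1+O(\log\log\log n/\log\log n)}\cdot\operatorname{polylog}(N\Delta)$$
(Theorem 15). Reading the input takes $\Omega(n)$ time, so the exponent $1+o(1)$ is optimal.

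The triangle inequality between letters is used in only one subroutine. We can drop it if the alphabet has size $n^{o(1)}$, or if the strings are uncompressed and all gaps cost the same (Theorem 16). We also show that the hardness of approximating DTW disappears once each warping step pays a penalty comparable to $\Delta$ (Corollary 17).

All of these results follow from one theorem about $(\min,+)$ products of $n$ Lipschitz kernels on a line (Theorem 14). Each run of $x$ becomes a single kernel, whatever its length.

**Other related work.** For uncompressed strings with unit costs, edit distance has polylogarithmic [AKO10] and constant-factor [CDGKS18, AN20] approximations in strongly subquadratic time. Mao and Rubinstein [MR26] gave an approximation scheme that saves a superpolylogarithmic factor, and a recent preprint of OpenAI [OAI26] gives one that runs in $N^{1+o(1)}$ time. For general metric costs, the best bounds we know of are factor $3+\epsilon$ in $\tilde O(N^{1.6})$ time [DKK26] (see also [MTW26]) and factor $3$ in $\tilde O(N^{40/21})$ time [Gor26]. For compressed strings at unit-cost distance $D$, there is an exact $\tilde O(n+D^2)$-time algorithm (see [GKLS22]).

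The closest earlier work is [OAI26], and our strategy is taken from it. That strategy improves a coarse table of estimates in passes, predicts the alignment from a cost-weighted telescoping variance (an idea related to [MR26]), and uses online learning near the prediction. Our coarse table and sampling lemma adapt [AKO10], with the threshold analysis used in [OAI26]. The new ingredients are the formulation by kernels, the evaluation of run kernels, and a different implementation of the strategy, based on nets, short windows, and a learner with truncated gains. Our proof does not invoke any result of [OAI26].

## 2 Technical Overview

This section describes the algorithm informally. Nothing later depends on it.

**Edit distance as a chain.** Cut an alignment after each run of $x$. At each cut, record the *shift*: how much more of $y$ than of $x$ has been consumed, measured in gap cost. The cost of run $i$ is then a function $c_i(s,s')$ of the shifts before and after it. This function is $1$-Lipschitz and is at least $|s'-s|$. The main algorithm uses no other property. DTW lacks the second one, because it can change the shift for free.

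**Rounds and delay.** Arrange the runs in a tree. Evaluating one given alignment visits each node once and takes linear time. Searching for the best alignment is expensive because every node tries many shifts for each child.

We therefore work in rounds. In round $t$, a node may read all of its children's estimates from earlier rounds, but only a few from round $t$. Evaluated lazily, this takes almost-linear time, provided that the number of rounds is much smaller than the height of the tree. If a node used earlier rounds only, information would climb one level per round, which is too slow. We need the *delay* per level to be $o(1)$.

**Step 1: Predicting the alignment.** Suppose that we have coarse cost estimates. Along an optimal alignment, the ratio of shift change to estimated cost is bounded, and it behaves almost like a martingale down the tree. At most nodes it is therefore nearly the same in all children. This determines the shifts at the children's boundaries up to a narrow *band*. The remaining nodes are rare enough to afford a full round of delay.

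**Step 2: Hints.** Following the predictions and sampling children gives a rough estimate of a node's value in the current round. We call it a *hint*. The errors of hints accumulate from level to level, so we compute them only inside short *windows* of the tree.

**Step 3: Learning what the hints miss.** A node always has a standing offer: the better of its hint and the best value from earlier rounds. A path in the band can beat this offer by only a little in any one round, and the total improvement over all rounds is bounded. Multiplicative weights collects almost all of a bounded gain that arrives in small pieces, while trying one path per round. This gives delay $o(1)$.

**Paper outline.** Section 3 reduces edit distance to the chain problem. Section 4 solves that problem and derives the time bounds. The proofs of the supporting lemmas are in Appendix A.

## 3 Preliminaries

We fix $\epsilon\in(0,1/2]$, and assume that $n$ is sufficiently large in terms of $\epsilon$. Logarithms are binary, and the powers of two are $1,2,4,\dots$. A *$\kappa$-approximation* of $v$ is a number in $[v,\kappa v]$. "With high probability" means with probability $1-n^{-c}$ for any desired constant $c$. The notation $\tilde O$ hides factors polylogarithmic in $N\Delta$.

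**Letters.** The costs $\delta$ are integers in $[0,\Delta]$ and can be evaluated in constant time. We write $\mathrm{gap}(a)=\delta(a,\bot)=\delta(\bot,a)\ge1$, and extend $\mathrm{gap}$ additively to strings. We call $\delta$ *admissible* if
$$|\mathrm{gap}(a)-\mathrm{gap}(b)|\le\delta(a,b)\le \mathrm{gap}(a)+\mathrm{gap}(b)\qquad\text{for all }a,b\in\Sigma .$$
The upper bound can be enforced without changing any edit distance. Every metric is admissible, and the lower bound is automatic when all gaps cost the same. As usual, $\mathrm{ED}$ is the minimum cost of an alignment, in which each letter takes part in one operation.

**Strings.** We write $x=a_1^{r_1}\cdots a_k^{r_k}$, and $y(p,p']$ for the letters of $y$ in positions $p+1,\dots,p'$. A *run query* asks for a $(1+\epsilon/20)$-approximation of $\mathrm{ED}(a_i^{r_i},y(p,p'])$.

**States.** A *state* is a pair $q=(s,s')$ of positions from a set $\Gamma$ of numbers. Its *drift* is $z(q)=s'-s$. We write $d(p,q)$ for the $\ell_1$ distance between states. A *split* of $q$ is a sequence of states $q_i=(s_{i-1},s_i)$, $1\le i\le m$, with $s_0=s$ and $s_m=s'$.

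**Definition 1.** A function $f$ on $\Gamma^2$ is *tight* if $f\ge|z|$ and $f$ is $1$-Lipschitz with respect to $d$. The *product* of $f_1,\dots,f_m$ maps $q$ to the minimum of $\sum_i f_i(q_i)$ over the splits of $q$. The *envelope* of a function $f$, defined on a nonempty set of states, is $\overline f(q)=\min_p\,(f(p)+d(p,q))$.

The following facts are immediate from the triangle inequality.

**Observation 2.** *Products and pointwise minima of tight functions are tight. If $f$ is at least some tight function $f_0$, then $\overline f$ is tight and $\overline f\ge f_0$. If the $f_i$ are tight and a split of $(s,s')$ has $\sum_i f_i(q_i)\le\rho$, then all of its positions are within $\rho$ of $s$.*

### 3.1 Computing Edit Distance with Chains

**Definition 3.** In the *chain problem*, $\Omega=\{0,\dots,N_0\}$ for a power of two $N_0\le n^4$, and $c_1,\dots,c_n:\Omega^2\to[0,N_0]$ are tight functions, called *kernels*. An oracle returns a $(1+\epsilon/20)$-approximation of any value $c_i(q)$. Given a state at which the product of the kernels has value $V$, we must output a number in $[V,(1+\epsilon)V+n^2]$.

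**Lemma 4.** *If $\delta$ is admissible, then computing a $(1+2\epsilon)$-approximation of $\mathrm{ED}(x,y)$ reduces to $\tilde O(1)$ chain problems with $n=k+\ell$. After $\tilde O(n)$ preprocessing, each oracle call takes at most $16$ run queries and $\tilde O(1)$ further time.*

*Proof.* See Appendix A. ∎

## 4 A $(1+\epsilon)$-Approximation Algorithm for Chains

Let $L=\lceil\log\log n\rceil$, and let $M$ be the least power of two that is at least $(\log n)^{1/4}$. The other parameters are as follows.

| Parameter | Role |
|---|---|
| $h=L^2$ and $B=M^h=2^{\Theta(L^3)}$ | height and number of leaves of a window |
| $H=\lceil\log_B n\rceil$ | number of levels of windows |
| $T=\lceil H/L^3\rceil$ | number of rounds |
| $A=2^{L^2}$ | initial approximation factor, and rounding precision |
| $\beta=L^{-20}$ | relative width of a band |
| $Q=\lceil(\log n)^{2/3}\rceil$ | spacing of anchor levels |
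| $\Lambda=64M^2/\beta^4$ | weight of the potential |

We append kernels equal to $|z|$ until there are $B^H$ kernels, and then add $1$ to every kernel. This increases the product by exactly $B^H\le Bn$, which the additive error $n^2$ absorbs. Place the kernels at the leaves of a complete $B$-ary tree, whose leaves have *level* $0$. For any interval $I$ of kernels, let $V(I,\cdot)\ge1$ denote their product.

**Two tools.** The first tool estimates many sums of tight functions from one shared sample.

**Lemma 5.** *Let $f_1,\dots,f_m$ be tight on $\Gamma^2$, where $\Gamma$ is an interval of integers. Let $\rho\ge1$, $\kappa\in[1,2]$, and $\lambda,\pi\in(0,1/2)$. Let $\mathcal Q$ be a list of tuples $(q_1,\dots,q_m)$ whose positions all lie within $\rho$ of one point. There is a procedure, running in time polynomial in $m|\mathcal Q|\log(1/\pi)/\lambda$, that queries the $f_i$ at*
$$m\cdot\big(\log(m|\mathcal Q|/\pi)/\lambda\big)^{O(1)}$$
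*states in total. With probability $1-\pi$, if all answers are $\kappa$-approximations, then it returns for every tuple a number in $[F,(1+\lambda)\kappa F+\lambda\rho]$, where $F=\sum_if_i(q_i)$.*

The second tool is the learner. Let $\Gamma_0,\dots,\Gamma_M$ be nonempty sets of size at most $R$, where $R\ge2$ and $|\Gamma_0|=|\Gamma_M|=1$. The *edges of layer $i$* are the pairs in $\Gamma_{i-1}\times\Gamma_i$. Each edge has a true cost $v(e)\ge0$. In round $t\le T$, each edge has a *price* $x_t(e)$ and each layer has a *hint* $a_{t,i}$. These do not depend on the learner's coins.

**Lemma 6.** *Suppose there are known numbers $m_i,\theta_i>0$, and numbers $\mathrm{low}_{t,i}$ that are nonincreasing in $t$, such that every edge $e$ of layer $i$ satisfies*
$$\min\{x_t(e),a_{t,i}\}\ge\max\{v(e),\mathrm{low}_{t,i}\},\qquad a_{t,i}\le\min\{2m_i,\ \mathrm{low}_{t,i}+\theta_i\}.$$
*Then there is a randomized rule, running in time $(MRT)^{O(1)}$, that outputs a number $y_t$ in each round. It reads the hints up to round $t$, the prices before round $t$, and only one round-$t$ price per layer. Each $y_t$ is at least $\sum_i\mathrm{low}_{t,i}$, and at least the true cost of some path. For every path $e_1,\dots,e_M$,*
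$$\mathbb E\sum_t y_t\le\sum_t\sum_i x_t(e_i)+O\Big(\log M\sqrt{\log R\cdot\textstyle\sum_i\theta_i\cdot\sum_im_i}\Big).$$

Both lemmas are proved in Appendix A.

**Seeds, nets, and proxies.** An *$\alpha$-seed* is a table $S$ with $V\le S\le\alpha V$ at every node and state. Our tables are random and are evaluated lazily. We store all random choices and oracle answers, so that repeated requests give the same result.

**Lemma 7.** *There is a table that is an $A$-seed with high probability, and whose entries at level $j$ can be evaluated in time $A^{O(j+1)}B^j$.*

A *pass* turns an $\alpha$-seed $S$, with $\alpha\le A$, into a better seed. We fix $S$ until the end of Lemma 13.

Call $q$ a *net point* of node $I$ if both of its coordinates are divisible by some power of two that is at least $S(I,q)/A^3$. Levels divisible by $Q$ are *anchor levels*. The *proxy* $W(I,\cdot)$ is defined as follows. On an anchor level, it is the envelope of $S(I,\cdot)$ restricted to the net points. On any other level, it is the product of the children's proxies.

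**Lemma 8.** *For every node $I$ and state $q$, the following hold.*

1. *There is a net point within distance $V(I,q)/A$ of $q$.*
2. *Let $U$ be a function on the net points with $V\le U\le S$. Then $V\le\overline U\le2\alpha V$. A $(1+1/A)$-approximation $\widetilde U(q)$ of $\overline U(q)$ can be computed from $A^{O(1)}$ values of $U$ and $S(I,\cdot)$.*
3. *The proxy is tight and $V\le W\le2\alpha V$. A $(1+3/A)$-approximation of $W(I,q)$ can be computed from $B^{O(Q)}$ values of $S$ at $I$ and its descendants.*

*In each case the time is polynomial in the stated number of values.*

Lemmas 7 and 8 are proved in Appendix A.

**Windows.** For $t=1,\dots,T$, the pass defines tables $U_t(I,\cdot)$ on the net points. They satisfy $V\le U_t\le S$ and are nonincreasing in $t$. At level $0$, $U_t$ is the smaller of $S$ and the oracle's answer.

At a higher node $I$, each net point $q_0=(s,s')$ has its own *window*. Let $g$ be the largest power of two that is at most $\max\{1,S(I,q_0)/(A^4B)\}$. Let $\Gamma$ consist of the multiples of $g$ in $\Omega$ within $3S(I,q_0)$ of $s$. Then $q_0\in\Gamma^2$ and $|\Gamma|\le B^2$.

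The window is the complete $M$-ary tree of height $h$ whose root is $I$ and whose leaves are the $B$ children of $I$. Inside it, all states and splits use positions from $\Gamma$. We denote its nodes by $J$, and the children of $J$ by $J_1,\dots,J_M$. We construct the following objects.

1. *Weights.* At a leaf, $w(J,\cdot)$ is the envelope of the approximations to $W(J,\cdot)$ on $\Gamma^2$, so $W\le w\le(1+3/A)W$. At an inner node, it is the product of the children's weights. All weights are tight and at least $V$.

2. *Guides.* For an inner node $J$ and $q=(s,s')$, let $P_i(\sigma)$ be the product of the weights of $J_1,\dots,J_i$, evaluated at $(s,\sigma)$. For $0<i<M$, let $\sigma_i\in\Gamma$ minimize the absolute value of
$$\mathrm{res}_i(\sigma)=\sigma-s-\frac{z(q)}{w(J,q)}P_i(\sigma).$$
Put $\sigma_0=s$ and $\sigma_M=s'$. The *guide* of $(J,q)$ is the split $\gamma_i(J,q)=(\sigma_{i-1},\sigma_i)$.

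3. *Bands.* Let $b=\lfloor\beta w(J,q)/M\rfloor$. The *band* of $(J,q)$ consists of the splits of $q$ with $|s_i-\sigma_i|\le b$ for all $i$. Let $m_i=w(J_i,\gamma_i)+2b$. We call $(J,q)$ *active* if $\sum_im_i\le(1+5\beta)w(J,q)$.

4. *Estimates at leaves.* Put $Y_t=\min\{w,\widetilde U_t\}$ and $G_t=\min\{w,\overline U_t\}$.

5. *Fallbacks and ideal hints.* At an inner node, put
$$K_t(J,q)=\min\Big\{w(J,q),\ \min_{\tau<t}\ \min_{\text{splits of }q}\ \sum_iY_\tau(J_i,q_i)\Big\},$$
$$G_t(J,q)=\min_{p\in\Gamma^2}\Big(d(p,q)+\min\Big\{K_t(J,p),\ \sum_iG_t(J_i,\gamma_i(J,p))\Big\}\Big).$$
The algorithm uses an approximation $\widehat G_t$ of $G_t$, given by Lemma 9 below.

6. *Estimates at inner nodes.* If $(J,q)$ is not active, then $Y_t(J,q)=K_t(J,q)$. Otherwise, run an independent copy of the rule of Lemma 6 on the band, with
$$x_t(e)=Y_t(J_i,e),\qquad a_{t,i}=\widehat G_t(J_i,\gamma_i)+2b,\qquad\theta_i=4b+7h\beta m_i,$$
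and put $Y_t(J,q)=\min\{K_t(J,q),y_t\}$.

Finally, $U_t(I,q_0)=\min\{S(I,q_0),Y_1(I,q_0),\dots,Y_t(I,q_0)\}$.

**Lemma 9.** *Let $J$ have height $j$ in its window, and suppose that $G_t$ is tight at its descendants. We can compute a number $\widehat G_t(J,q)$ that is a $(1+4h\beta)$-approximation of $G_t(J,q)$ with high probability. The computation uses the window's tables from earlier rounds, $O(\log n)(ML^{O(1)})^j$ values of $Y_t$ at leaves, and $B^{O(1)}$ time.*

*Proof.* See Appendix A. ∎

Only polynomially many hints are defined in total. In the analysis, we replace every inaccurate hint by the exact value $G_t$. The modified process agrees with the real one with high probability.

We first check that the learner's hypotheses hold.

**Lemma 10.** *At a window node of height $j$, the function $G_t$ is tight and nonincreasing in $t$, and*
$$V\le G_t\le w,\qquad Y_t\ge\max\{V,\ G_t-3j\beta w\}.$$
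*Moreover, Lemma 6 applies to every active pair $(J,q)$, with error term at most $L^{-6}w(J,q)$.*

*Proof.* We use induction on $j$. The claims are clear at the leaves. At an inner node, $K_t$ is nonincreasing in $t$ and lies between $V$ and $w$. The claims about $G_t$ follow from Observation 2. Also $K_t\ge G_t$, so it remains to consider $y_t$ at an active pair.

Take $v(e)=V(J_i,e)$ and
$$\mathrm{low}_{t,i}=G_t(J_i,\gamma_i)-2b-3(j-1)\beta m_i .$$
Every edge $e$ of layer $i$ is within distance $2b$ of $\gamma_i$. Hence $w(J_i,e)\le m_i$, and the induction hypothesis gives $x_t(e)\ge\max\{v(e),\mathrm{low}_{t,i}\}$. Likewise, $a_{t,i}\ge G_t(J_i,\gamma_i)+2b\ge\max\{v(e),\mathrm{low}_{t,i}\}$. The two upper bounds on $a_{t,i}$ follow from $\widehat G_t\le(1+4h\beta)G_t$ and $G_t(J_i,\gamma_i)\le m_i-2b$. The prices and hints depend only on coins at proper descendants of $J$. So Lemma 6 applies.

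It gives $y_t\ge V(J,q)$. Since the pair is active, it also gives
$$y_t\ge\sum_iG_t(J_i,\gamma_i)-\big(2\beta+3(j-1)\beta(1+5\beta)\big)w(J,q)\ge G_t(J,q)-3j\beta\, w(J,q).$$
Finally, $\sum_i\theta_i=O(h\beta)w(J,q)$ and $\log R=O(L^3)$. The error term is therefore $O(L\sqrt{L^3h\beta})\,w(J,q)=O(L^{-6.5})\,w(J,q)$. ∎

**The potential.** For a positive tight function $f$, define
$$\Phi_f=\frac{z^2}{f}+2f .$$
On the convex region $f\ge|z|$, this expression has derivative in $[1,2]$ with respect to $f$, and in $[-2,2]$ with respect to $z$. Thus $\Phi_f$ increases with $f$, is $4$-Lipschitz in the state, and lies in $[2f,3f]$.

The next lemma says that a split that barely increases the potential lies in the band.

**Lemma 11.** *Let $q_1,\dots,q_M$ be a split of $q$ at an inner node $J$, and let*
$$\mathrm{inc}=\sum_i\Phi_w(J_i,q_i)-\Phi_w(J,q).$$
*Then $\mathrm{inc}\ge0$. If $\mathrm{inc}\le w(J,q)/\Lambda$ and $|z(q)|\le(1-\beta)w(J,q)$, then $(J,q)$ is active and the split lies in its band.*

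*Proof.* Write $w,z$ for the weight and drift of $(J,q)$, and $w_i,z_i$ for those of $(J_i,q_i)$. Let $w_+=\sum_iw_i$ and $e=w_+-w\ge0$. Put
$$\mathrm{var}=\sum_i\frac{(z_i-zw_i/w_+)^2}{w_i}=\sum_i\frac{z_i^2}{w_i}-\frac{z^2}{w_+}.$$
Since $|z|\le w\le w_+$,
$$\mathrm{inc}=\mathrm{var}+2e-\frac{z^2e}{ww_+}\ge\mathrm{var}+e\ge0 .$$

Now assume the two hypotheses, and let $s_i$ be the positions of the split. By Cauchy–Schwarz, $s_i-s$ differs from $(z/w_+)\sum_{j\le i}w_j$ by at most $\sqrt{w_+\cdot\mathrm{var}}$. Replacing $z/w_+$ by $z/w$ changes the latter quantity by at most $e$. Moreover, $w\le P_i(s_i)+\sum_{j>i}w_j$, so
$$0\le\sum_{j\le i}w_j-P_i(s_i)\le e .$$
Together these give
$$|\mathrm{res}_i(s_i)|\le\sqrt{w_+\cdot\mathrm{var}}+2e\le4w/\sqrt\Lambda .$$
The same bound holds at $\sigma_i$, by its definition.

The function $P_i$ is $1$-Lipschitz and $|z/w|\le1-\beta$, so $\mathrm{res}_i$ increases at rate at least $\beta$. Hence
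$$|s_i-\sigma_i|\le\frac{8w}{\beta\sqrt\Lambda}=\frac{\beta w}{M}.$$
Positions are integers, so the split lies in the band. Finally, $\sum_im_i\le w_++4bM\le(1+5\beta)w$, so the pair is active. ∎

We can now bound the delay at one node. Let
$$\Psi(J,q)=\mathbb E\sum_{t=1}^TY_t(J,q)+\Lambda\,\Phi_w(J,q).$$

**Lemma 12.** *Every split of $q$ at an inner node $J$ satisfies $\Psi(J,q)\le\sum_i\Psi(J_i,q_i)+L^{-6}w(J,q)$.*

*Proof.* We use the notation of Lemma 11. The fallback gives $Y_1(J,q)\le w$, and $Y_t(J,q)\le\sum_iY_{t-1}(J_i,q_i)$ for $t>1$. Also $\sum_iY_T(J_i,q_i)\ge|z|$. Therefore
$$\sum_tY_t(J,q)\le\sum_t\sum_iY_t(J_i,q_i)+(w-|z|).$$
If $\mathrm{inc}>w/\Lambda$, then the last term is at most $\Lambda\cdot\mathrm{inc}$, and the potential pays for it. If $|z|>(1-\beta)w$, then the last term is at most $\beta w$. In the remaining case, Lemma 11 shows that the split is a path in an active band, and we use Lemmas 6 and 10 instead. In the last two cases the claim follows because $\mathrm{inc}\ge0$. ∎

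**Lemma 13.** *For every node $I$ and state $q$, we have $V(I,q)\le\widetilde U_T(I,q)$ and $\mathbb E\,\widetilde U_T(I,q)\le(1+\epsilon\alpha/8)\,V(I,q)$.*

*Proof.* The lower bound follows from Lemmas 8 and 10, by induction on the level. For the upper bound, let
$$\Theta(I,q)=\mathbb E\sum_{t=1}^T\overline U_t(I,q)+\Lambda\,\Phi_W(I,q).$$
This function is $(T+4\Lambda)$-Lipschitz and at most $(2T+6\Lambda)\alpha V$.

Fix a node $I$ with children $I_1,\dots,I_B$, a state $q^*$, and a split $(q_i^*)$ with $\sum_iV(I_i,q_i^*)=V(I,q^*)=:V^*$. Choose a net point $q_0$ within $V^*/A$ of $q^*$, and consider its window. Move the two ends of the split to $q_0$, and round its other positions down to multiples of $g$. By Observation 2, the result is a split $(q_i)$ of $q_0$ inside $\Gamma$. It satisfies
$$\sum_id(q_i,q_i^*)\le V^*/A+2B(g-1)\le2V^*/A .$$

This split assigns a state to every node of the window. At each height, the weights of these states sum to at most $\sum_iw(I_i,q_i)\le3\alpha V^*$. Summing Lemma 12 over the window gives
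$$\Psi(I,q_0)\le\sum_i\Psi(I_i,q_i)+3L^{-4}\alpha V^*.$$

We next compare $\Psi$ with $\Theta$. At the leaves of the window, $\Psi(I_i,q_i)\le(1+3/A)\Theta(I_i,q_i)$. At the root, $\overline U_t(I,q_0)\le Y_t(I,q_0)$. If $I$ is not on an anchor level, then also $W(I,q_0)\le w(I,q_0)$, so $\Theta(I,q_0)\le\Psi(I,q_0)$. On an anchor level, this inequality holds up to $\Lambda\Phi_W(I,q_0)\le7\Lambda\alpha V^*$.

The factor $1+3/A$ and the return to the starred states cost $O((T+\Lambda)\alpha V^*/A)$ in total, which is at most $L^{-4}\alpha V^*$. Hence
$$\Theta(I,q^*)\le\sum_i\Theta(I_i,q_i^*)+\big(4L^{-4}+7\Lambda\cdot[I\text{ is on an anchor level}]\big)\alpha V^* .$$

Apply this inequality recursively. At most $H/Q$ positive levels are anchor levels, and $7\Lambda/Q\le L^{-4}$. At level $0$, Lemma 8(1) gives $\overline U_t\le(1+\epsilon/20+3/A)V$. We obtain
$$\Theta(I,q^*)\le T(1+\epsilon/20+3/A)V^*+(6\Lambda+5HL^{-4})\alpha V^* .$$
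Since $\overline U_t$ is nonincreasing in $t$, we have $T\cdot\mathbb E\,\overline U_T\le\Theta$. As $T\ge H/L^3$ and $\Lambda\le T/L$, it follows that
$$\mathbb E\,\widetilde U_T(I,q^*)\le\big(1+\epsilon/20+O(\alpha/L)\big)V^*\le(1+\epsilon\alpha/8)V^* . \qquad∎$$

We are ready for the main theorem.

**Theorem 14.** *For every fixed $\epsilon$, the chain problem can be solved with high probability using $n^{1+O(\log\log\log n/\log\log n)}$ time and oracle calls.*

*Proof.* By Lemma 13 and Markov's inequality, each entry of $\widetilde U_T$ exceeds $(1+\epsilon\alpha/2)V$ with probability at most $1/4$. There are polynomially many entries. So the pointwise minimum of $O(\log n)$ independent copies is, with high probability, a $(1+\epsilon\alpha/2)$-seed. This is the output of the pass.

A pass at least halves $\alpha$ when $\alpha\ge4$. It takes $\alpha\le4$ to at most $2$, and $\alpha\le2$ to at most $1+\epsilon$. Starting from Lemma 7, we therefore have a $(1+\epsilon)$-seed after $L^2$ passes. We evaluate one entry of it, at the root. Appendix A shows that this takes $n^{1+O(\log L/L)}$ time. ∎

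### 4.1 Time-Bound for Metric Letter Distances

It remains to answer run queries. A substring of $y$ may contain many runs, so we cannot afford to scan it. Instead we sample around a precomputed center, as in coreset constructions for clustering [AV07, FL11].

**Theorem 15.** *Let $\delta$ be a metric on $\Sigma\cup\{\bot\}$. For every fixed $\epsilon>0$, a $(1+\epsilon)$-approximation of $\mathrm{ED}(x,y)$ can be computed from the RLE representations, with high probability, in time $\tilde O(n^{1+O(\log\log\log n/\log\log n)})$, where $n=k+\ell$.*

*Proof.* By Lemma 4 and Theorem 14, it suffices to answer each run query with high probability in $\tilde O(1)$ time, after $\tilde O(\ell)$ preprocessing.

*A formula.* Let $f=\mathrm{ED}(a^r,y(p,p'])$. Pairing a copy of $a$ with a letter $b$ saves $\mathrm{sav}(b)=\mathrm{gap}(a)+\mathrm{gap}(b)-\delta(a,b)\ge0$. Any set of at most $r$ positions can be paired, so an optimal alignment collects the $r$ largest savings. Put $\phi_\mu(b)=\max\{0,\mathrm{sav}(b)-\mu\}$. Then
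$$f=r\cdot\mathrm{gap}(a)+\mathrm{gap}(y(p,p'])-\min_{\mu\in\{0,\dots,2\Delta\}}\Big(r\mu+\sum_{p<j\le p'}\phi_\mu(y_j)\Big).\tag{1}$$
With $\phi_\mu(\bot)=0$, each $\phi_\mu$ is $2$-Lipschitz on $\Sigma\cup\{\bot\}$.

*Preprocessing.* Build a balanced binary tree on the runs of $y$. For the set $Z$ of positions below a tree node, and a letter $c$, let
$$E_Z(c)=\sum_{j\in Z}\min\{\delta(y_j,c),\mathrm{gap}(y_j)\}.$$
Let $c^*$ minimize $E_Z$, with value $E^*$, and let $\mathrm{gap}(Z)$ be the total gap cost of $Z$. We claim that a position $j\in Z$, drawn in proportion to $\mathrm{gap}(y_j)$, has $E_Z(y_j)\le8E^*$ with probability at least $1/8$.

This is trivial if $E^*\ge\mathrm{gap}(Z)/8$. Otherwise, let $C$ be the set of positions with $\delta(y_j,c^*)\le\mathrm{gap}(y_j)/2$. The positions outside $C$ have total gap cost at most $2E^*\le\mathrm{gap}(Z)/4$. Inside $C$, every gap cost lies between $\frac23\mathrm{gap}(c^*)$ and $2\,\mathrm{gap}(c^*)$. At least half of the positions in $C$ have $\delta(y_j,c^*)\le2E^*/|C|$, so we draw one of them with probability at least $\frac34\cdot\frac16$. For such a position, the triangle inequality gives $E_Z(y_j)\le E^*+2E^*+2E^*$. This proves the claim.

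Let the center $c_Z$ be the best of $O(\log n)$ draws. For $j\in Z$, let $o_j$ be whichever of $c_Z$ and $\bot$ is closer to $y_j$. We store the number of positions with $o_j=c_Z$, and the prefix sums of $\delta(y_j,o_j)$ over the runs in $Z$.

*Queries.* The range $(p,p']$ consists of at most two partial runs, which we handle exactly, and $O(\log\ell)$ sets $Z$. For each $Z$, the sum $\sum_j\phi_\mu(o_j)$ is known. If $E_Z(c_Z)=0$, this is the desired sum. Otherwise, draw $j\in Z$ in proportion to $\delta(y_j,o_j)$. The quantity
$$E_Z(c_Z)\cdot\frac{\phi_\mu(y_j)-\phi_\mu(o_j)}{\delta(y_j,o_j)}$$
is an unbiased estimate of the remainder, and has absolute value at most $2E_Z(c_Z)\le16E_Z(a)$. By Hoeffding's inequality, the mean of $O(\epsilon^{-2}\log(n\Delta))$ draws has error at most $\epsilon E_Z(a)/100$, for all $\mu$ simultaneously.

Every letter of $y(p,p']$ is either paired with $a$ or inserted, so $\sum_ZE_Z(a)\le f$. Substituting the estimates into (1) therefore gives $f$ within a factor $1\pm\epsilon/100$. The estimated objective is piecewise linear in $\mu$ with $\tilde O(1)$ integer breakpoints, so we can minimize it in $\tilde O(1)$ time. Dividing the result by $1-\epsilon/100$ answers the query. ∎

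### 4.2 Time-Bounds for Non-Metric Costs and Penalized DTW

**Theorem 16.** *Fix $\epsilon>0$ and let $\delta$ be admissible. A $(1+\epsilon)$-approximation of $\mathrm{ED}(x,y)$ can be computed with high probability in $\tilde O(|\Sigma|\,(k+\ell)^{1+o(1)})$ time. If all gaps cost the same, it can also be computed in $\tilde O(N^{1+o(1)})$ time, over any alphabet.*

*Proof.* For the first bound, answer a run query exactly. Count each letter in $y(p,p']$ by binary search, and take the $r$ largest savings.

For the second bound, treat every letter as a run. Let $\omega$ be the gap cost and let $m=p'-p$. The answer to a run query lies between $\omega(m-1)$ and $\omega(m+1)$. If $m\ge50/\epsilon$, return the upper bound. Otherwise scan the substring. ∎

The second bound covers, for example, the edit distance on real sequences [COO05], in which two points match if they are within a threshold of each other.

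For an integer $\omega\ge1$, let $\mathrm{DTW}_\omega(x,y)$ be the DTW distance in which each horizontal or vertical step pays an additional $\omega$ [HW23]. That is, a warping path from cell $(1,1)$ to cell $(|x|,|y|)$ pays $\delta(x_i,y_j)$ for each cell that it visits, and $\omega$ for each non-diagonal step.

**Corollary 17.** *Let $\delta$ be an integer metric on $\Sigma$ of diameter at most $\Delta$. For every fixed $\epsilon>0$, a $(1+\epsilon)(1+\Delta/\omega)$-approximation of $\mathrm{DTW}_\omega(x,y)$ can be computed with high probability in $(k+\ell)^{1+o(1)}\operatorname{polylog}(N\Delta\omega)$ time.*

*Proof.* Apply Theorem 15 with gap cost $\omega$ and substitution cost $\min\{\delta,2\omega\}$, which form a metric. A warping path yields an alignment of no greater cost: pair the letters of the first cell and of each cell entered diagonally.

Conversely, view an alignment as a lattice path from $(0,0)$, and map each point $(i,j)$ to the cell $(\max\{i,1\},\max\{j,1\})$. Each insertion or deletion now costs at most $\omega+\Delta$, and each substitution grows by a factor of at most $1+\Delta/\omega$. At most one diagonal step becomes non-diagonal. This happens only if the alignment begins with a gap, and that gap pays no penalty of its own. Hence $\mathrm{ED}\le\mathrm{DTW}_\omega\le(1+\Delta/\omega)\mathrm{ED}$. ∎

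Over Hamming space, a unit penalty thus allows a $(2+\epsilon)$-approximation in almost-linear time. With no penalty, every constant factor conditionally requires $(k\ell)^{1-o(1)}$ time [Wan26].

## 5 Conclusion

The edit distance of two RLE strings can be approximated to any fixed accuracy in almost the time needed to read them. Edit distance and DTW, whose exact complexities on RLE strings agree, are therefore conditionally separated by an almost-linear factor once approximation is allowed.

The result has limits. It is asymptotic, since the threshold on $n$ is very large, and the algorithm outputs a value rather than an alignment. It does not address constant-factor approximation of unpenalized DTW on uncompressed strings. Nor does it give an approximation scheme for penalized DTW. There, the cost of changing the shift depends on the cell, whereas Lemma 11 needs the Lipschitz constant to equal the least cost of a unit of drift. Removing that requirement seems the natural next step.

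## A Omitted Proofs

**Proof of Lemma 4.** Adding or removing a letter $b$ at either end of the second string changes an edit distance by at most $\mathrm{gap}(b)$. Indeed, if a removed letter $b$ was paired with $a$, we delete $a$ instead, and $\mathrm{gap}(a)\le\delta(a,b)+\mathrm{gap}(b)$. Admissibility also gives $\mathrm{ED}(u,v)\ge|\mathrm{gap}(u)-\mathrm{gap}(v)|$ for all strings $u,v$.

Let $\xi_i$ be the gap cost of the first $i$ runs of $x$, and let $\eta_p=\mathrm{gap}(y(0,p])$. For real $s,s'$, define
$$\mathcal C_i(s,s')=\min_{0\le p\le p'\le|y|}\Big(|\xi_{i-1}+s-\eta_p|+\mathrm{ED}(a_i^{r_i},y(p,p'])+|\eta_{p'}-\xi_i-s'|\Big).$$
This function is $1$-Lipschitz, and by the second fact it is at least $|s'-s|$.

The product of the $\mathcal C_i$ at $(0,\mathrm{gap}(y)-\mathrm{gap}(x))$ equals $\mathrm{ED}(x,y)$. Cutting an optimal alignment after each run shows that the product is at most $\mathrm{ED}(x,y)$. Conversely, take any split, with minimizers $(p_i,p_i')$, and put $p_0'=0$ and $p_{k+1}=|y|$. By the first fact and induction on the runs,
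$$\mathrm{ED}(x,y)\le\sum_{i=1}^k\mathrm{ED}(a_i^{r_i},y(p_i,p_i'])+\sum_{i=0}^{k}|\eta_{p_i'}-\eta_{p_{i+1}}| .$$
By the triangle inequality, this is at most the cost of the split.

To evaluate $\mathcal C_i(s,s')$, consider the two targets $\xi_{i-1}+s$ and $\xi_i+s'$. Let $\mathcal P$ contain the indices whose $\eta$-values are nearest to each target from below and from above, so $|\mathcal P|\le4$. Some minimizer has $p,p'\in\mathcal P$. Indeed, if $p<p'$, then moving an index outside $\mathcal P$ one step toward its target does not increase the objective. If $p=p'$, then the objective is a convex function of $\eta_p$ that is minimized between the targets, so an index in $\mathcal P$ is optimal. Thus $16$ run queries suffice.

It remains to rescale. Let $N_0\in[n^3,2n^3)$ be a power of two. Consider each power of two $D$ between $|\mathrm{gap}(y)-\mathrm{gap}(x)|$ and $2N\Delta$, and put $u=4D/N_0$. Let position $\sigma\in\Omega$ represent the shift $u(\sigma-N_0/2)$, and let $c_i=\min\{N_0,\mathcal C_i/u\}$. Pad with kernels $|z|$ until there are $n$. The same padding lets us assume that $n$ is large. Round the final shift to the nearest position.

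The resulting product $V$ satisfies $uV\ge\min\{4D,\mathrm{ED}-u\}$. If $\mathrm{ED}\le D$, then also $uV\le\mathrm{ED}+nu$. Let $\widehat V$ be the answer to this chain problem. We take the median of $\tilde O(1)$ repetitions, so that all guesses succeed together.

Whenever $u\widehat V<4D$, the integer $\lfloor u\widehat V+u\rfloor$ is at least $\mathrm{ED}$. We output the least such integer. For the smallest guess $D\ge\mathrm{ED}$, we have
$$u\widehat V+u\le(1+\epsilon)\mathrm{ED}+O(D/n)<4D.$$
Hence the output is at most $(1+2\epsilon)\mathrm{ED}$, including when $\mathrm{ED}=0$. ∎

**Proof of Lemma 5.** We may assume that $\lambda$ is small and prove the lemma with errors $O(\lambda)$. Let $a=\lambda^2\rho/(C\log(m|\mathcal Q|/\pi))$ for a large constant $C$. Draw independent thresholds $\tau_i$ uniformly from $\{a/m,2a/m,\dots,a\}$.

Consider a state $q$ in coordinate $i$ of a tuple. Let $g$ be the largest power of two that is at most $\max\{1,\lambda(|z(q)|+\tau_i)/12\}$. Round both positions down to the grid $\min\Gamma+g\mathbb Z$, and query $f_i$ at the resulting state $q^\circ$. Let $v$ be the answer plus $d(q,q^\circ)$. Since $d(q,q^\circ)\le\lambda(f_i(q)+\tau_i)/6$,
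$$f_i(q)\le v\le\kappa f_i(q)+\lambda(f_i(q)+\tau_i)/2 .$$
In particular, $v\ge\tau_i$ implies $v\le(1+2\lambda)\kappa f_i(q)$. Let $\psi_i(v)=\max\{v,a\}$ if $v\ge\tau_i$, and $\psi_i(v)=0$ otherwise. This function is nondecreasing, so
$$\psi_i(f_i(q))\le\psi_i(v)\le\psi_i\big((1+2\lambda)\kappa f_i(q)\big).\tag{2}$$

The outer arguments in (2) do not depend on the thresholds. For a fixed $v_i\ge a$, we have $\psi_i(v_i)=v_i$. For a fixed $v_i<a$, the variable $\psi_i(v_i)$ takes values in $\{0,a\}$ and has mean in $[v_i-a/m,v_i]$. By a Chernoff bound,
$$\Big|\sum_i\psi_i(v_i)-\sum_iv_i\Big|\le\lambda\sum_iv_i+\lambda\rho$$
except with probability $2e^{-\Omega(\lambda^2\rho/a)}$. With probability $1-\pi/2$, this holds for both sides of (2) and for all tuples. We return $(\sum_i\psi_i(v)+\lambda\rho)/(1-\lambda)$ for each tuple.

We now count the queries. A state rounded with spacing $g$ has $|z|<24g/\lambda$, and $\lambda\tau_i/24<g\le\rho$. Each spacing thus gives $O(\rho/(g\lambda))$ rounded states, and $f_i$ is queried $O(\rho/(\lambda^2\tau_i))$ times. The variables $a/\tau_i$ are independent, at most $m$, and have mean at most $1+\ln m$. By a Chernoff bound, their sum is $O(m\log(m/\pi))$ with probability $1-\pi/2$. We abort otherwise. This gives the stated bound. ∎

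**Proof of Lemma 6.** We define an output $y_t(Z,u,u')$ for every dyadic range $Z$ of layers and every pair $u,u'$ of end vertices. For a single layer, it is the price of the edge.

Otherwise, let $Z_0,Z_1$ be the halves of $Z$. For each middle vertex $c$, let
$$X_t(c)=y_t(Z_0,u,c)+y_t(Z_1,c,u').$$
Define the standing offer and the gains by
$$C_t=\min\Big\{\min_{\tau\le t}\sum_{i\in Z}a_{\tau,i},\ \min_{\tau<t}\min_cX_\tau(c)\Big\},\qquad r_t(c)=\max\{0,C_t-X_t(c)\}.$$
Draw $c_t$ with probability proportional to $\prod_{\tau<t}(1+\eta r_\tau(c))$, where $\eta>0$ is chosen below. This is the Prod rule of [CMS07]. Output
$$y_t(Z,u,u')=\min\{C_t,X_t(c_t)\}=C_t-r_t(c_t).$$
Evaluating the output for the whole range follows one middle vertex per subrange, so it reads one current price per layer.

By induction on $Z$, both $C_t$ and $X_t(c)$ are at least the true cost of some path from $u$ to $u'$. They are also at least $\sum_{i\in Z}\mathrm{low}_{t,i}$, because these numbers are nonincreasing in $t$. This proves the two lower bounds.

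Write $\theta_Z$ and $m_Z$ for the sums of $\theta_i$ and $m_i$ over $Z$. The second lower bound gives $r_t(c)\le\theta_Z$. Also $C_{t+1}\le C_t-\max_cr_t(c)$, and all offers and prices are nonnegative. Hence $\sum_tr_t(c)\le C_1\le2m_Z$ for every $c$.

Condition on the coins of the subranges. In round $t$, the total weight is multiplied by $1+\eta\,\mathbb E\,r_t(c_t)$. Since $x-x^2/2\le\ln(1+x)\le x$ for $x\ge0$, every $c$ satisfies
$$\ln R+\eta\sum_t\mathbb E\,r_t(c_t)\ge\sum_t\ln(1+\eta r_t(c))\ge\eta\sum_tr_t(c)-\eta^2\theta_Zm_Z .$$
Take $\eta$ within a factor of two of $\sqrt{\ln R/(\theta_Zm_Z)}$. As $X_t(c)\ge C_t-r_t(c)$, we get
$$\mathbb E\sum_ty_t(Z,u,u')\le\mathbb E\sum_tX_t(c)+O\big(\sqrt{\log R\cdot\theta_Zm_Z}\big).$$
Apply this to every dyadic range along the given path. At each of the $\log M$ depths, Cauchy–Schwarz gives $\sum_Z\sqrt{\theta_Zm_Z}\le\sqrt{\sum_i\theta_i\sum_im_i}$. ∎

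**Proof of Lemma 7.** Refine the tree to arity $m=M^L$, so that each level becomes $L$ levels. At a leaf, let $F$ be the kernel. At a node $I$ with children $I_i$, let
$$F(I,(s,s'))=\min_{\sigma\in\Omega}\Big(|s-\sigma|+|\sigma-s'|+\sum_iF(I_i,(\sigma,\sigma))\Big).$$
By induction, $F$ is tight and at least $V$. For an upper bound, let $(q_i)$ be a split that attains $V(I,q)$, and take $\sigma=s$. Each $q_i$ is within $2V(I,q)$ of $(s,s)$, so
$$F(I,q)\le(2m+1)V(I,q)+\sum_iF(I_i,q_i).$$
Hence $F\le(1+(2m+1)\log n)V\le AV/2$.

We estimate $F$ recursively, with $\lambda=1/(30\log n)$. For each power of two $\rho\le n^{8}$, list the positions $\sigma$ within $\rho$ of $s$, with spacing $\max\{1,\lfloor\lambda\rho/m\rfloor\}$. Estimate their sums by Lemma 5, with inverse-polynomial failure probability. Return the least resulting objective.

Every candidate is at least $F$. Suppose that the children's estimates are $\kappa$-approximations, and consider $\rho\in[F,2F)$. The objective is $(2m+2)$-Lipschitz in $\sigma$, so some listed position has objective at most $F+4\lambda\rho$. The result is therefore a $(1+12\lambda)\kappa$-approximation. Over at most $\log n$ levels, the factor stays below $2$.

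Each call makes $m(\log n)^{O(1)}$ recursive calls and spends $A^{O(1)}$ further time. Over $L$ levels, the number of calls is multiplied by $BA^{O(1)}$. A union bound over all entries completes the proof. ∎

**Proof of Lemma 8.** We omit $I$ from the notation. We use the following fact twice. If $g$ is a power of two with $V(q)\le A^2g/2$, then rounding $q$ down to multiples of $g$ gives a net point $q^\circ$, because
$$S(q^\circ)\le A(V(q)+2g)\le A^3g.\tag{3}$$

(1) Take the least such $g$. If $g=1$, then $q^\circ=q$. Otherwise, $d(q,q^\circ)\le2g\le8V(q)/A^2\le V(q)/A$.

(2) The lower bound is Observation 2. Part (1) gives $\overline U\le\alpha(1+1/A)V+V/A\le2\alpha V$.

Let $g_0$ be the largest power of two that is at most $\max\{1,S(q)/A^8\}$. Define $\widetilde U(q)$ by restricting the envelope's minimum to net points on the $g_0$-grid within distance $3AS(q)$ of $q$. There are $A^{O(1)}$ grid points to examine.

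An unrestricted minimizer $p$ lies within $2AS(q)$ of $q$. Suppose it is off the grid. Then $g_0>1$, and since $p$ is a net point, $V(p)\le S(p)\le A^3g_0/2$. Apply (3) to $p$ with $g=Ag_0$. This gives a net point $p^\circ$ on the grid, with $U(p^\circ)\le A^4g_0$ and $d(p,p^\circ)\le2Ag_0$. Using $p^\circ$ in place of $p$ loses at most $2A^4g_0\le V(q)/A$.

(3) Tightness and the bounds hold on anchor levels by part (2), and products preserve them. The proxy is a product of $m\le B^Q$ envelopes. An optimal split stays within $2AS(q)$ of $s$. Round its inner positions toward $s$, with spacing $\max\{1,\lfloor S(q)/(2mA^2)\rfloor\}$. This loses at most $S(q)/A^2\le V(q)/A$. Dynamic programming over the $O(mA^3)$ rounded positions, using part (2) for each envelope, gives a $(1+1/A)^2$-approximation. ∎

**Proof of Lemma 9.** At a leaf, $Y_t$ is a $(1+1/A)$-approximation of $G_t$. At an inner node, with $q=(s,s')$, we return the least of three kinds of candidates.

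- The value $\min_p(d(p,q)+K_t(J,p))$, which is known from earlier rounds.
- The sum of the $M$ recursive estimates along the guide of $q$.
- For each $\rho=g,2g,4g,\dots$ below $2g|\Gamma|$, and each $p$ whose guide lies within $\rho$ of $s$, the value $d(p,q)$ plus an estimate of $\sum_iG_t(J_i,\gamma_i(J,p))$. For each $\rho$, these estimates come from one use of Lemma 5, in units of $g$, with $\lambda=\beta$ and $\pi=B^{-3}$.

Suppose that the recursive estimates are $\kappa$-approximations. Then every candidate is at least $G=G_t(J,q)$. If $G$ is attained by a fallback, or by the guide of $q$, then one of the first two candidates is at most $\kappa G$.

Otherwise, $G$ is attained by the guide of some $p\ne q$. Then $G\ge g$, and by tightness that guide lies within $G$ of $s$. It is therefore listed for some $\rho<2G$, and its candidate is at most $(1+3\beta)\kappa G$. Over the whole window, the factor is at most $(1+1/A)(1+3\beta)^h\le1+4h\beta$.

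Since $\log B=O(L^3)$, each call makes $ML^{O(1)}$ recursive calls. Lemma 5 is used at most $B^2$ times, so the computation fails with probability at most $1/B$. Take the median of $O(\log n)$ repetitions. ∎

**The running time in Theorem 14.** Consider the evaluation of one entry of $U_t$ at level $j\ge1$. It has three parts.

First, the weights, guides, and net tests take $B^{O(Q)}$ time and seed entries, at levels at most $j$.

Second, we compute all tables of the window for the rounds before $t$. This takes at most $Z=B^{O(1)}$ time and entries of tables $U_\tau$, with $\tau<t$, at level $j-1$.

Third, we evaluate $Y_t$ at the root of the window. Each learner reads one price per child. So we visit at most $M^{h-i}$ entries at height $i$, and each asks for $M$ hints at height $i-1$. By Lemma 9, we need $O(h\log n)L^{O(h)}B$ leaf values in total. Each needs $A^{O(1)}$ entries of $U_t$. Thus we use at most $XB$ entries of $U_t$ at level $j-1$, where $X=2^{O(L^2\log L)}$.

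Suppose that each seed entry at level $j$ takes time at most $C(3XB)^j$. The time $\mathrm{time}(t,j)$ for an entry of $U_1,\dots,U_t$ at level $j$ then satisfies
$$\mathrm{time}(t,j)\le XB\cdot\mathrm{time}(t,j-1)+Z\cdot\mathrm{time}(t-1,j-1)+B^{cQ}C(3XB)^j$$
for a constant $c$. By induction, $\mathrm{time}(t,j)\le3B^{cQ}C(3XB)^jZ^t$, since each of the three terms is at most a third of this bound.

An entry of the new seed uses $A^{O(1)}$ entries of the old seed and of the copies of $U_T$. So one pass multiplies $C$ by $B^{O(Q+T)}$. By Lemma 7, we may start with $C=A^{O(1)}$. After $L^2$ passes, the time at the root is
$$B^H\cdot(3X)^H\cdot B^{O((Q+T)L^2)}\le Bn\cdot n^{O(\log L/L)}\cdot n^{O(1/L)}=n^{1+O(\log L/L)}.$$

All tables are built by additions and minima from integers, oracle answers, and outputs of Lemma 5. The error bounds leave room to round the latter two up to multiples of $1/n$. Hence rationals of $\operatorname{polylog}n$ bits suffice throughout. Arithmetic, random sampling, and the dictionary of stored choices add only a polylogarithmic factor. ∎
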